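\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Eu}{\mathrm{Eu}}
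\newcommand{\quant}{\mathrm{quant}}
\newcommand{\Der}{\mathsf{Der}}
\newcommand{\HH}{\mathsf{HH}}
\newcommand{\HP}{\mathsf{HP}}
\newcommand{\HdR}{\mathsf{H}_{\mathrm{dR}}}
\newcommand{\hg}{\hat g}
\newcommand{\Vo}{V^\circ}

\title{Inverting the canonical quantization by periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kontsevich asked in 2001 whether the inverse of his quantization map, from quadratic algebras to quadratic Poisson structures, can be expressed through the periods of a Gauss--Manin connection. We show that it can, on every component of the space of Poisson structures on $\PP^{n-1}$ whose general member is tangent to a log canonical anticanonical divisor. There is no restriction on the dimension or on the rank of the bracket, and no presentation of the quantized algebras is needed. We obtain a generic local Torelli theorem for the corresponding noncommutative projective spaces, and algebraic differential equations in $\hbar$ for the invariants of the canonical quantization. Together with an elementary argument for unstable brackets, this answers the question for all components of the space of Poisson structures on $\PP^3$.
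\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $V=\CC^n$ with $n\ge 3$. Kontsevich's formula \cite{Kon03} turns a quadratic Poisson structure on $V$ into an associative algebra with $n$ generators and quadratic relations. It defines an isomorphism $\quant$ between the formal neighbourhood of zero in the scheme of quadratic Poisson structures and the formal neighbourhood of the polynomial ring in the scheme of quadratic algebras \cite[\S2.3]{Kon01}. Both schemes are of finite type. The isomorphism, however, is transcendental, and it is presented as a sum over graphs that one does not know how to evaluate.

Kontsevich expected $\quant$ to be built from the exponential function for the bracket $\{x,y\}=xy$, and from elliptic functions for Sklyanin's brackets. The inverses of these functions are integrals of algebraic forms, and he asked whether $\quant^{-1}$ can in general be expressed ``in terms of periods (Gauss--Manin connection)'' \cite[\S2.3]{Kon01}. He later proposed a method: compare the Gauss--Manin connections on the periodic cyclic homology of the two sides \cite{Kon08}.

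Lindberg and Pym \cite{LP24} developed the Poisson side of this proposal, and carried out the comparison for tori, where it gives $q=e^\hbar$. Starting from that case, Matviichuk, Pym and Schedler \cite{MPS24} identified the canonical quantizations of filtered deformations of toric log symplectic structures. Both arguments use an explicit family of algebras. A general comparison of mixed Hodge structures, for manifolds with a normal crossings Poisson compactification, is announced in \cite{LP24}.

Here we answer Kontsevich's question for Poisson structures of log Calabi--Yau type on projective spaces of any dimension. The strategy is his. The work lies in two points. First, formality theorems concern $\hbar$-adically complete algebras, whereas an algebraic connection must come from algebras of finite type. Second, the relevant divisors are often far from normal crossings, and Poisson structures need not lift to their resolutions \cite{Pol97,LMPZ26}.

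\subsection{Pairs}
Let $\cO=\CC[x_1,\dots,x_n]$, let $\mu=\dd x_1\wedge\dots\wedge\dd x_n$, and let $G=\mathsf{GL}(V)$.

\begin{definition}
A \defn{Poisson pair} $(\sigma,g)$ consists of a quadratic Poisson bivector $\sigma$ on $V$ and a Casimir function $g$ that is homogeneous of degree $n$. It is \defn{log canonical} if $(V,\operatorname{div}g)$ is a log canonical pair. We put $\Vo=V\setminus\{g=0\}$.
\end{definition}

Log canonical pairs amount to Poisson structures on $\PP^{n-1}$ with a chosen equation for a log canonical anticanonical Poisson divisor (Remark \ref{rmk:proj}). The canonical quantization of $(\hbar\sigma,g)$ is a \defn{quantum pair} $(A,\hg)$: a quadratic algebra with a central element of degree $n$.

\subsection{Cyclic homology}
The quantum counterpart of $\Vo$ is the finitely generated algebra $A[\hg^{-1}]$. We do not complete it. Our first result computes its periodic cyclic homology, always taken in weight zero.

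\begin{mainthm}[see Theorem \ref{thm:compare}]\label{thm:A}
Let $(\sigma,g)$ be a Poisson pair over a field $L\supset\CC$, with $g\ne0$, and let $(A,\hg)$ be its canonical quantization over $k=L(\!(\hbar)\!)$. There is an isomorphism
\[
\HP_m(A[\hg^{-1}])\cong\bigoplus_{j\in\mathbb Z}\HdR^{m+2j}(\Vo/L)\otimes_L k
\]
that takes Getzler's connection to the classical Gauss--Manin connection.
\end{mainthm}

The analogous statement for the completed algebra follows from the work of Cattaneo, Felder and Willwacher \cite{CFW11}, which is our main input. The left-hand side above has the advantage that it descends, with its connection, to any field of definition of $(A,\hg)$.

\subsection{Period maps}
Let $\fP$ and $\fA$ be the schemes of Poisson pairs and of quantum pairs. Quantization takes each irreducible component $Z\subset\fP$ to a component $S\subset\fA$. Call $Z$ \defn{log canonical} if its general member is. Following \cite{Kon08,LP24}, the \defn{semiclassical periods} of a log canonical pair are the integrals
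\begin{equation}\label{eq:periods}
\int_\gamma e^{\iota_\sigma}\frac{\mu}{g},\qquad \gamma\in\bigoplus_j\mathsf H_{n-2j}(\Vo;\CC).
\end{equation}

\begin{mainthm}[see Theorem \ref{thm:main} and Corollary \ref{cor:inverse}]\label{thm:B}
Let $Z$ be a log canonical component. The periodic cyclic homology of the generic pair in $S$ defines an algebraic vector bundle with integrable connection $(\cH,\nabla)$ on a dense open subset of $S$, together with a line subbundle $\ell$. Quantization identifies the periods of $\ell$ with the semiclassical periods, up to a common factor. The resulting period maps $\wp_{\mathrm q}$ on $S$ and $\wp_{\mathrm{cl}}$ on $Z$ are generically immersions modulo $G$. In this sense,
\[
\quant^{-1}=\wp_{\mathrm{cl}}^{-1}\circ\wp_{\mathrm q}\qquad\text{modulo }G.
\]
\end{mainthm}

Thus ratios of the integrals \eqref{eq:periods} give local coordinates on $Z/G$, and in these coordinates $\quant^{-1}$ is given by ratios of solutions of a linear differential system with algebraic coefficients on $S$. The system is constructed from the algebras alone, with no reference to graphs.

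\subsection{Consequences}
Write the relations of a quadratic algebra as the graph of a linear map $r:\wedge^2V^*\to\mathrm S^2V^*$, and let $r(\hbar\sigma)$ be the relations of the canonical quantization.

\begin{mainthm}[see Theorem \ref{thm:ode}]\label{thm:C}
Let $Z$ be a log canonical component and let $f$ be a $G$-invariant polynomial in $r$. There is a nonzero polynomial $P$ with complex coefficients such that, for every $(\sigma,g)\in Z$, the series $y=f(r(\hbar\sigma))$ satisfies
\[
P\big(y,\,\hbar\partial_\hbar y,\,\dots,\,(\hbar\partial_\hbar)^my\big)=0.
\]
\end{mainthm}

At the opposite extreme from log canonical structures are those that are unstable for the action of $G$. For these, $\quant$ and its inverse are polynomial maps (Proposition \ref{prop:unstable}). On $\PP^3$ the two cases account for all components.

\begin{mainthm}[see Corollary \ref{cor:P3}]\label{thm:D}
On four of the six components of the space of Poisson structures on $\PP^3$, the map $\quant^{-1}$ is given by periods as in Theorem \ref{thm:B}. On the other two it is polynomial.
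\end{mainthm}

These results fall short of a complete answer to Kontsevich's question. We do not treat components that are neither log canonical nor unstable. In particular, Theorem \ref{thm:B} concerns only the unimodular lift to $V$ of a Poisson structure on $\PP^{n-1}$. Also, a quantum ``period'' here means a formal solution of the noncommutative Gauss--Manin system. We do not prove that the monodromy of this system on $S$ preserves a lattice.

\section{Pairs and their quantization}

All fields contain $\CC$, and $\Der(F)$ denotes the $\CC$-linear derivations of a field $F$. We write $\fg$ for the Lie algebra of $G$, viewed as the linear vector fields on $V$, and $\Eu\in\fg$ for the Euler field. The \defn{weight} is the grading in which $x_i$ and $\dd x_i$ have weight one. For a bivector $\tau$ we put $\Lie_\tau=\dd\iota_\tau-\iota_\tau\dd$. If $\sigma$ is Poisson, then
\begin{equation}\label{eq:conj}
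u\dd\circ e^{\iota_\sigma/u}=e^{\iota_\sigma/u}\circ(\Lie_\sigma+u\dd);
\end{equation}
see \cite[\S3]{LP24}. We call $\sigma$ \defn{unimodular} if $\Lie_\sigma\mu=0$.

\subsection{The two parameter spaces}
Let $W=\wedge^2V\otimes\cO_2=\mathsf{Hom}(\wedge^2V^*,\mathrm S^2V^*)$. The scheme $\fP\subset W\times\cO_n$ is defined by the equations $[\sigma,\sigma]=0$ and $[\sigma,g]=0$.

An element $r\in W$ also defines a quadratic algebra $A$, whose relations are the graph of $r$. Let $\mathfrak Q\subset W$ be the locally closed subscheme over which the symmetrization maps $\cO_j\to A_j$ are isomorphisms for $j\le n+1$. Let $\fA\subset\mathfrak Q\times\cO_n$ be the closed subscheme on which the given element $\hg\in\cO_n\cong A_n$ commutes with the generators. By Drinfeld's theorem \cite{Dri92}, the completion of $\mathfrak Q$ at $0$ parametrizes flat graded deformations of $\cO$. It is the formal scheme used in \cite[\S2.3]{Kon01}.

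Let $\cU$ be Kontsevich's formality morphism. For a Poisson bivector $\pi$ with pronilpotent coefficients, it gives a star product $\star$ and a tangent map $\cU_1^\pi$. The latter is a quasi-isomorphism from the Poisson cochain complex to the Hochschild cochain complex of $\star$ \cite[\S8]{Kon03}. These constructions are $G$-equivariant, so they preserve weights when $\pi$ is quadratic. We put
\[
\quant(\pi,g)=(A,\hg),\qquad A=(\cO,\star),\quad \hg=\cU_1^\pi(g).
\]

\begin{lemma}\label{lem:formal}
The map $\quant$ is a $G$-equivariant isomorphism from the completion of $\fP$ along $\sigma=0$ to the completion of $\fA$ along $r=0$.
\end{lemma}

\begin{proof}
After forgetting $g$ and $\hg$, this is proved in \cite[\S2.3]{Kon01}. For a fixed $\pi$ with coefficients in a nilpotent ideal, $\cU_1^\pi$ induces a bijection on zeroth cohomology. It therefore identifies the Casimirs of weight $n$ with the central elements of weight $n$.
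\end{proof}

\subsection{Components}\label{sec:components}
Let $Z\subset\fP$ be an irreducible component, with its reduced structure. It is invariant under $G$ and under rescaling of $\sigma$. Put
\[
L=\CC(Z),\qquad k=L(\!(\hbar)\!),
\]
and let $(\sigma,g)$ be the tautological pair over $L$. Let $S\subset\fA$ be the Zariski closure of the $k$-point $\quant(\hbar\sigma,g)$, and put $K=\CC(S)\subset k$. Derivations of $L$ act on $k$ coefficientwise.

\begin{proposition}\label{prop:component}
The variety $S$ is an irreducible component of $\fA$, and restriction to $K$ gives an isomorphism
\begin{equation}\label{eq:der}
\Der(L)\otimes_Lk\;\cong\;\Der(K)\otimes_Kk
\end{equation}
that respects the vector fields induced by $\fg$.
\end{proposition}

\begin{proof}
Grade the ring $R=\CC[\fP]$ by the degree in $\sigma$, so that its completion along $\sigma=0$ is $\widehat R=\prod_jR_j$. Let $\mathfrak p\subset R$ be the ideal of $Z$. Then $\mathfrak p\widehat R$ is the kernel of the evaluation map $\widehat R\to L[[\hbar]]$ at $(\hbar\sigma,g)$, so it is prime. It is minimal, since any smaller prime contracts to $\mathfrak p$.

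By Lemma \ref{lem:formal}, $\operatorname{Spec}\widehat R$ is also flat over $\fA$. A flat map takes minimal primes to minimal primes, so $S$ is a component. Now complete at a closed point $(0,g_0)\in Z$. A formal branch of $Z$ at this point is also a formal branch of $S$, so $\dim S=\dim Z$.

The two sides of \eqref{eq:der} thus have the same dimension. The leading terms in $\hbar$ of $r$ and $\hg$ are $\hbar\sigma$, up to a nonzero constant, and $g$. The coefficients of $\sigma$ and $g$ generate $L$, so the restriction map is injective. The last assertion follows from equivariance.
\end{proof}

\section{Semiclassical periods}

In this section $L$ is a finitely generated field over $\CC$, and $g\in\cO_n\otimes L$ is log canonical. The results of complex geometry that we use apply over $L$ by the Lefschetz principle.

\subsection{Logarithmic forms}
Compactify $V$ to $\PP^n$, with hyperplane $H$ at infinity, and let $D$ be the closure of $\{g=0\}$. Away from the origin, $\PP^n$ is a line bundle over $H$, and $D$ is pulled back from $H$. Hence $(\PP^n,D+H)$ is log canonical. The form $\mu/g$ has divisor $-D-H$.

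Choose a log resolution $p:Y\to\PP^n$ that is an isomorphism over $\Vo$, and let $E=Y\setminus\Vo$. We do not ask that any Poisson structure lift to $Y$. We use two facts.
\begin{itemize}
\item The sheaves $p_*\Omega^j_Y(\log E)$ are reflexive \cite[Theorem 1.5]{GKKP11}.
\item The spectral sequence $\mathsf H^i(\Omega^j_Y(\log E))\Rightarrow\HdR^{i+j}(\Vo)$ degenerates at $E_1$ \cite[3.2.13]{Del71}. In particular, global logarithmic forms are closed and inject into cohomology.
\end{itemize}

\begin{lemma}\label{lem:log}
Let $\tau$ be a quadratic bivector with $[\tau,g]=0$. Then $\mu/g$ and $\iota_\tau\mu/g$ extend to logarithmic forms on $(Y,E)$. Consequently $[\mu/g]\ne0$, the form $\iota_\tau\mu/g$ is closed, and its class vanishes only if $\tau=0$.
\end{lemma}

\begin{proof}
Let $\beta$ be either form. Then $g\beta$ is regular on $V$ and $\dd g\wedge\beta=0$, so $g\,\dd\beta$ is regular too. Since $g$ is reduced, $\beta$ is logarithmic at the generic points of $D$. It is invariant under scaling, so it is logarithmic at the generic point of $H$. The claims now follow from the two facts above.
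\end{proof}

Let $(\sigma,g)$ be a log canonical pair. The lemma gives $\Lie_\sigma\mu=g\,\dd(\iota_\sigma\mu/g)=0$, so $\sigma$ is unimodular. By \eqref{eq:conj}, we obtain the \defn{period vector}
\[
\varpi(\sigma,g)=\Big[e^{\iota_\sigma}\frac\mu g\Big]\in\mathsf H:=\bigoplus_{j\ge0}\HdR^{n-2j}(\Vo/L).
\]

\begin{remark}\label{rmk:proj}
Every Poisson structure on $\PP^{n-1}$ has a unique unimodular quadratic Poisson lift \cite{Bon93,Pol97}. Suppose that it is tangent to a log canonical divisor $\{g=0\}$ of degree $n$. For any Poisson lift $\sigma'$ we have $\{g,-\}=g\,\xi$, where $\xi$ is a linear Poisson vector field. Then $\sigma'-\frac1n\Eu\wedge\xi$ is a Poisson lift with Casimir $g$. By the above, it is the unimodular one.
\end{remark}

\subsection{The Torelli property}
A derivation $\delta\in\Der(L)$ acts on the coefficients of tensors on $\Vo$, with $\delta x_i=0$. The induced operator $\nabla_\delta$ on de Rham cohomology is the Gauss--Manin connection.

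\begin{proposition}\label{prop:torelli}
Let $(\sigma,g)$ be a log canonical pair over $L$, with period vector $\varpi$, and let $\delta\in\Der(L)$. Then $\nabla_\delta\varpi\in L\varpi$ if and only if there is $\xi\in\fg\otimes L$ such that $\delta g=\xi(g)$ and $\delta\sigma=\Lie_\xi\sigma$.
\end{proposition}

For a normal crossings boundary, this is the local Torelli theorem for log Calabi--Yau manifolds in \cite{KKP08} and \cite[Theorem D]{LP24}. Working over a field lets us allow singularities, since a derivation of $L$ deforms the resolution along with the divisor.

\begin{proof}
Suppose that $\xi$ exists. Then $\delta-\Lie_\xi$ kills $\sigma$ and $g$, and rescales $\mu$. It induces $\nabla_\delta$ on cohomology, so $\nabla_\delta\varpi\in L\varpi$.

Conversely, suppose that $\nabla_\delta\varpi=c\varpi$. We first use the component of degree $n$. Put $\omega=\mu/g$. Choose an affine cover $\{Y_i\}$ of $Y$, and derivations $\delta_i$ of $\cO(Y_i)$ that extend $\delta$ and preserve the ideal of $E$. The class $\nabla_\delta[\omega]$ lies in the Hodge subspace $F^{n-1}$. Its image in
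\[
F^{n-1}/F^n=\mathsf H^1(\Omega^{n-1}_Y(\log E))
\]
is represented, up to sign, by the cocycle $\iota_{\delta_i-\delta_j}\omega$ \cite[\S1.4]{Kat72}. This image vanishes, because $[\omega]\in F^n$. Hence
\[
\iota_{\delta_i-\delta_j}\omega=\beta_i-\beta_j
\]
for some logarithmic forms $\beta_i$ on $Y_i$. Define rational vector fields $\xi_i$ by $\iota_{\xi_i}\omega=\beta_i$. The derivations $\delta_i-\xi_i$ then agree, and give one derivation $\tilde\delta$ of $L(x_1,\dots,x_n)$ that extends $\delta$.

Outside a subset of codimension two in $\PP^n$, the map $p$ is an isomorphism and $\omega$ generates $\Omega^n_Y(\log E)$. There the fields $\xi_i$ are regular and tangent to $D+H$, and so is $\tilde\delta$. The coefficientwise extension of $\delta$ is regular on $\PP^n$ and tangent to $H$. Thus $\eta=\delta-\tilde\delta$ is a vector field on $\PP^n_L$ that is regular in codimension one, hence regular, and is tangent to $H$. In other words, $\eta$ is an affine linear vector field on $V$.

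The polynomial $\tilde\delta g=\delta g-\eta(g)$ has degree at most $n$ and is divisible by $g$. So it equals $ag$ for some $a\in L$. Let $\xi$ be the linear part of $\eta$ plus $\frac an\Eu$. Comparing terms of degree $n$ gives $\delta g=\xi(g)$.

Next we use the component of degree $n-2$. The operator $\delta'=\delta-\Lie_\xi$ kills $g$ and induces $\nabla_\delta$. It rescales $\omega$, and since $[\omega]\neq0$ the factor is $c$. Put $\tau=\delta'\sigma$. Applying $\delta'$ to $[\sigma,g]=0$ gives $[\tau,g]=0$. Moreover
\[
\delta'(\iota_\sigma\omega)=\iota_\tau\omega+c\,\iota_\sigma\omega,
\]
so the hypothesis gives $[\iota_\tau\omega]=0$. By Lemma \ref{lem:log}, $\tau=0$.
\end{proof}

\subsection{Examples}

\begin{example}[Plane cubics]
Let $n=3$, let $g$ define a smooth cubic curve, and let $\iota_\sigma\mu=\lambda\,\dd g$. Then $\varpi=[\mu/g]+\lambda[\dd g/g]$. Up to constant factors, the semiclassical periods are $\lambda$ and the two periods of the curve.
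\end{example}

\begin{example}[Log symplectic structures]
Let $n=2m+1$ and let $\sigma$ be unimodular. The one-form $\iota_\sigma^m\mu$ is closed, so it equals $\dd g$ for a polynomial $g$ of degree $n$. This polynomial is a Casimir, and it defines the degeneracy divisor on $\PP^{2m}$. Log canonicity is an open condition. So our results apply to every component containing a structure whose degeneracy divisor has normal crossings. This includes the components obtained by smoothing toric log symplectic structures in \cite{MPS20,MPS24}, of which there are at least forty for $\PP^4$. It does not matter whether the smoothing diagram has cycles, a case excluded from the identification of the canonical quantization in \cite{MPS24}.
\end{example}

\section{Cyclic homology of the quantum complement}

\subsection{Getzler's connection}\label{sec:getzler}
Let $B$ be a weight-graded algebra over a field $F$. Let $(C(B),b,\mathsf B)$ be the weight zero part of its normalized Hochschild mixed complex. We write $\HH(B)$ for the homology of $b$, and $\HP(B)$ for that of $(C(B)(\!(u)\!),b+u\mathsf B)$. Hochschild homology in another weight $w$ is denoted $\HH(B)_w$.

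Suppose that $\HH(B)$ is concentrated in degrees $0,\dots,n$. Then the $u$-adic spectral sequence has finitely many nonzero terms in each total degree. The filtration is complete and exhaustive, so the spectral sequence converges to $\HP(B)$. In particular, $\HP(B)$ commutes with extension of the ground field.

Given $\delta\in\Der(F)$, extend it to a weight-preserving additive map of $B$ with $\delta(1)=0$ and $\delta(fa)=\delta(f)a+f\delta(a)$ for $f\in F$. The derivative $\delta m$ of the product $m$ is a Hochschild cocycle. Getzler's connection \cite{Get93} is induced by
\[
\nabla_\delta=\delta+u^{-1}\hat I_{\delta m},
\]
where $\hat I_\phi$ is the cyclic extension of the cap product, in the conventions of \cite[\S1.1]{CFW11}. Two extensions of $\delta$ differ by a Hochschild one-cochain $\phi$. By the Cartan formula
\[
u\Lie_\phi=[b+u\mathsf B,\hat I_\phi]-\hat I_{b\phi},
\]
they induce the same operator on $\HP(B)$. It follows that $\nabla$ is compatible with field extensions. It is also compatible with inclusions of graded algebras, since we may choose an extension of $\delta$ that preserves the subalgebra.

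\subsection{Formality}
For the rest of this section, $(\sigma,g)$ is a Poisson pair over a field $L$, with $g\neq0$. It need not be log canonical. Put $k=L(\!(\hbar)\!)$, $\pi=\hbar\sigma$ and $\partial=\hbar\partial_\hbar$. Let $(A,\hg)$ be the quantization over $k$.

The star product is bidifferential, so it extends to
\[
\widehat B=\bigoplus_w\cO(\Vo)_w(\!(\hbar)\!).
\]
Here $\hg$ is central and invertible, so we have an inclusion
\[
B:=A[\hg^{-1}]\subset\widehat B.
\]
The derivations in $\Der(L)$, as well as $\partial$, act coefficientwise on $\widehat B$. For such a derivation $\delta$, the derivative of the star product is $\cU_1^\pi(\delta\pi)$.

Let $\cV_0,\cV_1$ be the first two components of Shoikhet's formality morphism for chains, twisted by $\pi$. The map $\cV_0$ takes Hochschild $j$-chains to $j$-forms, and reduces to the Hochschild--Kostant--Rosenberg map modulo $\hbar$. We use the following known properties.

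\begin{theorem}\label{thm:formality}
\leavevmode
\begin{enumerate}
\item \textup{(Shoikhet \cite{Sho03}, Willwacher \cite{Wil11})} We have $\cV_0b=\Lie_\pi\cV_0$ and $\cV_0\mathsf B=\dd\cV_0$.
\item \textup{(Calaque--Rossi \cite{CR11})} On Hochschild homology, $\cV_0$ takes multiplication by $\hg$ to multiplication by $g$.
\item \textup{(Cattaneo--Felder--Willwacher \cite[Proposition 1.4]{CFW11})} If $\gamma$ is a bivector with $[\pi,\gamma]=0$, then
\[
\big(\iota_\gamma+\tfrac u2\dd\Lie_\gamma\big)\cV_0-\cV_0\hat I_{\cU_1^\pi(\gamma)}+u\cV_1(\gamma)
\]
is a null-homotopic map of periodic complexes.
\end{enumerate}
\end{theorem}

These results are stated in the references for smooth functions on affine space. All the maps and homotopies are given by universal, $G$-equivariant polydifferential formulas. The identities follow from relations among graph weights and the stated bracket conditions. They therefore hold for $A$ and for $\widehat B$.

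Let $\Omega$ be the weight zero part of the de Rham complex of $\Vo$ over $L$. By the Cartan formula for $\Eu$, it computes $\HdR(\Vo/L)$, which is finite-dimensional. By (1) and \eqref{eq:conj}, the operator $e^{\iota_\pi/u}\cV_0$ induces, on setting $u=1$, a map
\[
\chi:\HP_m(B)\to\HP_m(\widehat B)\to\bigoplus_j\HdR^{m+2j}(\Vo/L)\otimes_Lk.
\]

\begin{lemma}\label{lem:flat}
We have $\chi\nabla_\delta=\nabla_\delta\chi$ for $\delta\in\Der(L)$ and for $\delta=\partial$.
\end{lemma}

\begin{proof}
This is the argument for \cite[Theorem 1.3]{CFW11}. By \S\ref{sec:getzler} we may work in $\widehat B$, with the coefficientwise extension of $\delta$. Let $c$ be a periodic cycle, and put $\gamma=\delta\pi$, $\alpha=\cV_0c$ and $\beta=e^{\iota_\pi/u}\alpha$. We have $\delta\alpha=\cV_1(\gamma)c+\cV_0\delta c$. So (3) gives
\[
\delta\alpha+u^{-1}\iota_\gamma\alpha+\tfrac12\dd\Lie_\gamma\alpha\equiv\cV_0\nabla_\delta c
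\]
modulo boundaries. Apply $e^{\iota_\pi/u}$. The first two terms become $\delta\beta$. Since $\Lie_\gamma$ commutes with $\iota_\pi$, the third becomes $\frac12(\dd-u^{-1}\Lie_\pi)\Lie_\gamma\beta$. This is exact, because $\Lie_\gamma$ and $\Lie_\pi$ take closed forms to exact ones.
\end{proof}

\subsection{Removing the completion}
Let $\mathsf P$ be the homology of $(\Omega,\Lie_\sigma)$, the weight zero Poisson homology of $\Vo$. It may be infinite-dimensional, in which case $\mathsf P\otimes_Lk$ is a proper subspace of $\mathsf P(\!(\hbar)\!)$.

\begin{lemma}\label{lem:HH}
The map $\HH(B)\to\mathsf P(\!(\hbar)\!)$ induced by $\cV_0$ is injective, with image $\mathsf P\otimes_Lk$.
\end{lemma}

\begin{proof}
Let $\mathsf P_w$ be the Poisson homology of $(V,\sigma)$ in weight $w$. In each weight, the normalized Hochschild complex of the star product on $V$ is a bounded complex of finite free $L[[\hbar]]$-modules. The same holds for the forms on $V$. As $\cV_0$ is a quasi-isomorphism modulo $\hbar$, it induces isomorphisms
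\begin{equation}\label{eq:weight}
\HH(A)_w\cong\mathsf P_w\otimes_Lk.
\end{equation}
Hochschild homology commutes with central localization \cite{Bry89}. Poisson homology commutes with inverting a Casimir, since $\Lie_\sigma$ is linear over Casimirs. By Theorem \ref{thm:formality}(2), we obtain
\[
\HH(B)=\varinjlim\big(\HH(A)_{jn},\hg\big)\cong\varinjlim\big(\mathsf P_{jn},g\big)\otimes_Lk=\mathsf P\otimes_Lk.
\]
This isomorphism sends $\hg^{-j}c$ to $g^{-j}\cV_0(c)$. By Theorem \ref{thm:formality}(2) applied to $\widehat B$, the image of $g^{-j}\cV_0(c)$ in $\mathsf P(\!(\hbar)\!)$ is $\cV_0(\hg^{-j}c)$.
\end{proof}

In particular, $\HH(B)$ is concentrated in degrees $0,\dots,n$.

Suppose that $\sigma$ is unimodular. By \eqref{eq:weight}, $\HH_n(A)_n$ is a line; let $\mu_A$ be a generator. Since $\HH(B)$ vanishes above degree $n$, the class $\hg^{-1}\mu_A$ lifts uniquely to negative cyclic homology. Its image
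\[
\omega_A\in\HP_n(B)
\]
is the \defn{quantum volume class}. Up to a scalar, it depends only on $(A,\hg)$.

\begin{theorem}\label{thm:compare}
The map $\chi$ is an isomorphism, and it is horizontal for $\Der(L)$ and $\partial$. If $\sigma$ is unimodular, then $\chi(\omega_A)$ is a nonzero multiple of $[e^{\hbar\iota_\sigma}\mu/g]$.
\end{theorem}

\begin{proof}
Horizontality is Lemma \ref{lem:flat}. Let $E_s$ be the $u$-adic spectral sequence of the complex $(\Omega[u^{\pm1}],\Lie_\sigma+u\dd)$ over $L$. The target of $\cV_0$ is the complex
\[
\big(\Omega(\!(\hbar)\!)[u^{\pm1}],\ \hbar\Lie_\sigma+u\dd\big).
\]
Multiplying $u^j\Omega^p(\!(\hbar)\!)$ by $\hbar^{p-j}$ removes the factor $\hbar$ from its differential. The functor $M\mapsto M(\!(\hbar)\!)$ is exact, so the spectral sequence of the target is $E_s(\!(\hbar)\!)$. Thus $\cV_0$ gives a morphism of spectral sequences
\[
\phi_s:E_s(B)\to E_s(\!(\hbar)\!).
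\]

We claim that $\phi_s$ is injective with image $E_s\otimes_Lk$ for all $s\ge1$. For $s=1$ this is Lemma \ref{lem:HH}. If it holds for $s$, then $\phi_s$ is an isomorphism of complexes onto $E_s\otimes_Lk$. So $\phi_{s+1}$ is an isomorphism onto the homology $E_{s+1}\otimes_Lk$, followed by the natural map to $E_{s+1}(\!(\hbar)\!)$. The latter map is injective, and the claim follows.

The spectral sequences stabilize after finitely many pages. By \eqref{eq:conj}, $E_\infty$ is an associated graded of the periodized de Rham cohomology, so it is finite-dimensional in each degree. Hence $E_\infty\otimes_Lk=E_\infty(\!(\hbar)\!)$. Thus $\phi_\infty$ is an isomorphism, and so is $\chi$.

Finally, represent $\omega_A$ by $c_0+uc_1+\cdots$, where $c_j$ is a Hochschild $(n+2j)$-chain. For degree reasons, $\cV_0c_j=0$ when $j>0$. By Lemma \ref{lem:HH}, the $n$-form $\cV_0c_0$ is homologous to a nonzero multiple of $\mu/g$. There are no boundaries in top degree, so it equals that multiple.
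\end{proof}

\section{The inverse of the quantization map}

\subsection{The quantum period map}
Let $Z\subset\fP$ be a log canonical component, and keep the notation $S,L,K,k$ of \S\ref{sec:components}. Let $(A_K,\hg)$ be the tautological quantum pair over $K$. Its extension to $k$ is the quantization $(A,\hg)$ of the generic point of $Z$. Put
\[
\cH=\HP_n(A_K[\hg^{-1}]).
\]
Hochschild homology commutes with field extension. So by \S\ref{sec:getzler}, $\cH\otimes_Kk=\HP_n(A[\hg^{-1}])$, and the quantum volume class can be chosen in $\cH$. We denote it by $\omega$ and put $\ell=K\omega$.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item The $K$-vector space $\cH$ has finite dimension $\sum_jb_{n-2j}(\Vo)$, and $\nabla$ is integrable. Thus $(\cH,\nabla,\ell)$ defines an algebraic flat bundle with a line subbundle on a dense open subset of $S$.
\item There is an isomorphism $\chi:\cH\otimes_Kk\to\mathsf H\otimes_Lk$, horizontal for $\Der(L)$ and $\partial$, that takes $\ell\otimes_Kk$ to the line spanned by $\varpi(\hbar\sigma,g)$.
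\item The differentials of the two period maps,
\begin{align*}
\dd\wp_{\mathrm{cl}}&:\Der(L)\to\mathsf H/L\varpi,&\delta&\mapsto\nabla_\delta\varpi,\\
\dd\wp_{\mathrm q}&:\Der(K)\to\cH/\ell,&\delta&\mapsto\nabla_\delta\omega,
\end{align*}
have kernels spanned by the vector fields induced by $\fg$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (2) and the dimension formula follow from Theorem \ref{thm:compare}. Integrability is Getzler's theorem \cite{Get93}. The assertion about $\dd\wp_{\mathrm{cl}}$ is Proposition \ref{prop:torelli}.

Let $N$ be the endomorphism of $\mathsf H$ that acts by $j$ on $\HdR^{n-2j}$. Then
\begin{equation}\label{eq:scaling}
\varpi(\hbar\sigma,g)=\hbar^N\varpi(\sigma,g),
\end{equation}
and $\hbar^N$ is horizontal for $\Der(L)$. Hence $\hbar^{-N}\chi$ and the isomorphism \eqref{eq:der} identify $\dd\wp_{\mathrm q}\otimes_Kk$ with a nonzero multiple of $\dd\wp_{\mathrm{cl}}\otimes_Lk$. Since \eqref{eq:der} respects the vector fields induced by $\fg$, the assertion about $\dd\wp_{\mathrm q}$ follows.
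\end{proof}

We restate this in terms of integrals. Take a small ball around a general point of $Z$, over which the varieties $\Vo$ form a topologically trivial family. Let $M\supset L$ be the field of meromorphic functions on the ball. Let $\gamma_0,\dots,\gamma_d$ be a locally constant basis of $\bigoplus_j\mathsf H_{n-2j}(\Vo;\CC)$, with $\int_{\gamma_0}\varpi\ne0$. The ratios
\[
t_i=\int_{\gamma_i}e^{\iota_\sigma}\frac\mu g\;\Big/\int_{\gamma_0}e^{\iota_\sigma}\frac\mu g
\]
are rational under rescaling of $\sigma$, so $t_i(\hbar\sigma,g)\in M(\!(\hbar)\!)$. By \eqref{eq:der}, the derivations of $K$ extend to $M(\!(\hbar)\!)$.

\begin{corollary}\label{cor:inverse}
The functions $t_i$ are locally constant along the $G$-orbits, and a subset of them gives coordinates transverse to the orbits. There is a basis of horizontal functionals $\Pi_0,\dots,\Pi_d:\cH\to M(\!(\hbar)\!)$ such that
\[
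t_i\big(\quant^{-1}(A,\hg)\big)=\frac{\Pi_i(\omega)}{\Pi_0(\omega)}.
\]
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{thm:main}(3) for $\wp_{\mathrm{cl}}$. For the second, take $\Pi_i=\int_{\gamma_i}\circ\,\chi$ and apply Theorem \ref{thm:main}(2).
\end{proof}

This proves Theorem \ref{thm:B}.

\subsection{Differential equations in $\hbar$}
The grading operator $N$ is horizontal. We transport it by $\chi$ to a horizontal endomorphism of $\cH\otimes_Kk$. Let $N_{ij}\in k$ be its entries in a $K$-basis of $\cH$.

Choose a $K$-linear complement $T\subset\Der(K)$ to the span of $\fg$. By Theorem \ref{thm:main}(3), $\dd\wp_{\mathrm q}$ is injective on $T$. Choose a $K$-linear left inverse $s:\cH/\ell\to T$.

\begin{theorem}\label{thm:ode}
The velocity of the curve $\hbar\mapsto\quant(\hbar\sigma,g)$ is given by
\begin{equation}\label{eq:velocity}
\partial|_K\equiv s(N\omega)\pmod{\fg\otimes k}.
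\end{equation}
Every $G$-invariant function $f\in K\subset k$ satisfies an equation $P(f,\partial f,\dots,\partial^mf)=0$, where $P$ is a nonzero polynomial over $\CC$.
\end{theorem}

\begin{proof}
By \eqref{eq:scaling}, $\nabla_\partial\varpi(\hbar\sigma,g)=N\varpi(\hbar\sigma,g)$. So Theorem \ref{thm:main}(2) gives $\dd\wp_{\mathrm q}(\partial|_K)=N\omega$ modulo $\ell\otimes k$. This proves \eqref{eq:velocity}.

Let $F=K(N_{ij})\subset k$, a finitely generated extension of $\CC$. Let $\Gamma$ be the connection matrix of $\cH$. For any $k$-linear combination $\delta$ of $\partial$ and elements of $\Der(L)$, the horizontality of $N$ reads
\[
\delta N=[N,\Gamma(\delta|_K)].
\]
Thus $\delta|_F$ depends only on $\delta|_K$. Moreover, $\delta$ preserves $F$ whenever $\delta|_K\in\Der(K)\otimes_KF$.

Let $v\in\Der(L)\otimes_Lk$ correspond to $s(N\omega)\in T\otimes_KF$ under \eqref{eq:der}. Then $v$ preserves $F$. By \eqref{eq:velocity}, $\partial-v$ agrees on $F$ with an element of $\fg\otimes k$.

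Let $F^\fg\subset F$ be the subfield killed by $\fg$, which acts on $k$ through its action on $L$. For $h\in F^\fg$ we have $\partial h=v(h)\in F$. Since $\partial$ commutes with $\fg$, in fact $\partial h\in F^\fg$. So $F^\fg$ is stable under $\partial$. It contains $f$ and has finite transcendence degree over $\CC$. Hence the derivatives $\partial^jf$ are algebraically dependent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $f$ is an invariant polynomial in $r$, its image in $k$ is the series $f(r(\hbar\sigma))\in\CC[Z][[\hbar]]$. The equation in Theorem \ref{thm:ode} has constant coefficients, so it specializes to every point of $Z$.
\end{proof}

\begin{remark}
The coefficients of $f(r(\hbar\sigma))$ are $G$-invariant polynomials in $\sigma$. So the same equation holds for every quadratic Poisson structure whose orbit closure meets the closure of the image of $Z$ in $W$, even if that structure has no Casimirs.
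\end{remark}

\subsection{Unstable brackets}
Kontsevich's formula for $x_i\star x_j$ makes sense for any quadratic bivector. Thus $r=\sum_{j\ge1}r_j$ is a $G$-equivariant formal automorphism of $W$, where $r_j$ is homogeneous of degree $j$. Let $\mathcal N\subset W$ be the null cone, consisting of the vectors whose orbit closure contains zero. The following is a standard weight argument.

\begin{proposition}\label{prop:unstable}
The series $r$ and $r^{-1}$ restrict to mutually inverse polynomial maps of $\mathcal N$.
\end{proposition}

\begin{proof}
For a cocharacter $\lambda$ of a fixed maximal torus, let $W_\lambda^+$ be the sum of its positive weight spaces. There are only finitely many such subspaces; choose one $\lambda$ for each. By the Hilbert--Mumford criterion, $\mathcal N$ is the union of the sets $G\cdot W^+_\lambda$.

An equivariant map of degree $j$ takes $W_\lambda^+$ into the sum of the weight spaces of weight at least $j$. So it preserves $W^+_\lambda$, and it vanishes there once $j$ exceeds the largest weight. Apply this to the homogeneous terms of $r$ and $r^{-1}$.
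\end{proof}

\subsection{Projective three-space}
The space of Poisson structures on $\PP^3$ has six irreducible components \cite{CLN96,LPT13}, denoted
\[
\mathsf L(1,1,1,1),\quad\mathsf L(1,1,2),\quad\mathsf R(2,2),\quad\mathsf R(1,3),\quad\mathsf S(2,3),\quad\mathsf E(3).
\]
See \cite{Pym15} for their unimodular lifts and the corresponding families of algebras.

\begin{corollary}\label{cor:P3}
Each of the first four components is dominated by a log canonical component of $\fP$, so Theorems \ref{thm:B} and \ref{thm:C} apply. On the last two, $\quant$ and $\quant^{-1}$ are polynomial.
\end{corollary}

\begin{proof}
A general member of one of the first four components is tangent to a normal crossings quartic surface, whose components have the degrees given in the label. By Remark \ref{rmk:proj}, it comes from a log canonical pair. Every log canonical pair is unimodular, so some log canonical component of $\fP$ dominates the given component.

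A general member of $\mathsf S(2,3)$ has the form $\partial_{x_4}\wedge\zeta$, where $\zeta$ is a quadratic vector field in $x_1,x_2,x_3$. It has nonzero weight for the rescaling of $x_4$. A general member of $\mathsf E(3)$ is the wedge product of the two generators of a linear action of the affine group of the line. It has nonzero weight for the torus of that group. Both components therefore lie in $\mathcal N$, and Proposition \ref{prop:unstable} applies.
\end{proof}

\end{document}
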